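\documentclass[reqno, 11pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\mean}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\me}{\mathrm{e}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\pk}{\mathfrak{a}}
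\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\Var}{\mathbf{Var}}
\DeclareMathOperator{\Cov}{\mathbf{Cov}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Maximum of the inhomogeneous DGFF]{A sharp mixing threshold for the maximum of the discrete Gaussian free field with random conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60G70; 60G15; 60K37; 82B44; 35B27}
\keywords{Gaussian free field; extreme values; random conductance model; potential kernel; Boolean model}

\begin{abstract}
We study the maximum of the two-dimensional discrete Gaussian free field with stationary ergodic random conductances. Andres, Slowik and Sokol conjectured that, under a moment condition, it obeys the same limit theorem as for constant conductances. We disprove this and find the rate of mixing at which it becomes true. Suppose that the conductances are at least $\lambda$, have effective conductivity $\bar a$, and are strongly mixing at a polynomial rate with exponent $\beta$. If $\beta > 2(\bar a/\lambda - 1)$, then, for almost every environment, the centred maximum converges in law to a Gumbel variable with a random shift given by critical Gaussian multiplicative chaos. The threshold is sharp: below it, a Boolean model of inclusions has a larger leading order, which we compute for all $\beta$. For i.i.d.\ conductances that need not be bounded away from zero, the threshold is an exponential moment of order $\pi\bar a/4$ of the resistances.
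\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The two-dimensional discrete Gaussian free field (DGFF) is the basic example of a logarithmically correlated Gaussian field, and its extreme values are understood in great detail, see \cite{Bi20} for a survey. After centring, its maximum converges to a Gumbel variable with a random shift \cite{BDG01, BZ12, BDZ16a}, and the shift is governed by critical Gaussian multiplicative chaos \cite{BL16, BL18, BL20}. It is natural to ask whether this picture survives in a crystal with impurities, that is, when the Laplacian is weighted by random conductances as in \cite{CI03, BS11}. Andres, Slowik and Sokol \cite{ASS25} proved that ergodicity and a moment condition are enough for the rescaled field to converge to a continuum Gaussian free field. They conjectured that the same hypotheses give the limit theorem for the maximum. Here we show that the conjecture is false, even for uniformly elliptic conductances, and we determine how much mixing is needed to make it true. The answer is a phase transition at a polynomial rate, with an explicit exponent that depends only on the ratio between the effective conductivity and the smallest conductance. We also identify the limit law above this threshold, the largest possible leading order below it, and the corresponding threshold for degenerate i.i.d.\ conductances.

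\subsection{The model}
Let $E_2$ be the set of nearest neighbour edges of $\Z^2$ and $\Omega = (0,\infty)^{E_2}$. The shifts act on $\Omega$ by $(\tau_z\omega)(\{x,y\}) = \omega(\{x+z,y+z\})$. We consider a law $\prob$ on $\Omega$, with expectation $\mean$, under the standing hypothesis of the conjecture in \cite{ASS25}.

\begin{assumption}\label{ass:law}
The law $\prob$ is stationary and ergodic under the shifts, and there are $p, q \in (1,\infty)$ with $1/p + 1/q < 1$ such that $\mean[\omega(e)^p] + \mean[\omega(e)^{-q}] < \infty$ for every $e \in E_2$.
\end{assumption}

Let $X$ be the random walk with generator
\[
  (\mathcal{L}^\omega u)(x) = \sum_{y \sim x} \omega(\{x,y\})\,\bigl(u(y) - u(x)\bigr),
\]
and let $\mathrm{E}^\omega_x$ be the expectation for the walk started at $x$. For finite $U \subset \Z^2$ we write $\tau_U$ for the exit time from $U$ and $g_U$ for the Green's function of $\mathcal{L}^\omega$ with zero boundary values outside $U$. The \emph{inhomogeneous DGFF} on $U$ is the centred Gaussian field with covariance $g_U$. We write $\bP^\omega$ and $\bE^\omega$ for its law and expectation.

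The homogenized matrix $\bar A$ is the symmetric positive definite matrix given by
\begin{equation}\label{eq:Ahom}
  \bp \cdot \bar A \bp = \inf_{F \in L^\infty(\prob)} \sum_{i=1}^2 \mean\Bigl[\omega(\{0,e_i\})\,\bigl(\bp_i + F\circ\tau_{e_i} - F\bigr)^2\Bigr], \qquad \bp \in \R^2 .
\end{equation}
By the quenched invariance principle \cite{ADS15, Bi11}, for $\prob$-a.e.\ $\omega$ the diffusively rescaled walk started at $0$ converges in law to a Brownian motion with covariance matrix $2\bar A$. We set
\[
  \bar a = \sqrt{\det \bar A}, \qquad \bar g = \frac{1}{2\pi\bar a}, \qquad S = (\bar A/\bar a)^{-1/2},
\]
and call $\bar a$ the \emph{effective conductivity}. The variance of the field at the centre of a box of side $n$ is asymptotic to $\bar g\log n$, see \cite{ADS20}.

Fix a bounded, simply connected Lipschitz domain $D \subset \R^2$, and let $\varphi$ be the inhomogeneous DGFF on $D_n = nD \cap \Z^2$. Let $M_n$ be its maximum, let $x_n$ be the site where the maximum is attained, and put
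\[
  m_n = \sqrt{\bar g}\,\Bigl(2\log n - \frac34 \log\log n\Bigr).
\]
For a domain $V$, let $Z^V$ be the random measure of Biskup and Louidor that describes the extremes of the homogeneous DGFF in $V$, see Theorem~\ref{thm:BL} below. By \cite{BL20} it is a constant multiple of the critical Gaussian multiplicative chaos of the continuum free field in $V$. We define a random measure on $D$ by $Z(O) = Z^{SD}(SO)$.

\begin{definition}\label{def:hom}
We say that $\prob$ has \emph{homogeneous extremes} if there is a deterministic constant $C_* \in (0,\infty)$ such that, for $\prob$-a.e.\ $\omega$, the pair $(x_n/n,\, M_n - m_n)$ converges in law under $\bP^\omega$ to a pair $(x_*, M_*)$ with
\begin{equation}\label{eq:limit}
  \bP\bigl[x_* \in O,\ M_* \le t\bigr] = \bE\biggl[\frac{Z(O)}{Z(D)}\, \exp\Bigl(-C_*\, Z(D)\, \me^{-2t/\sqrt{\bar g}}\Bigr)\biggr]
\end{equation}
for all Borel sets $O \subset D$ and all $t \in \R$.
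\end{definition}

Conjecture~1.16 of \cite{ASS25} asserts that, when $D$ is a square, Assumption~\ref{ass:law} implies the convergence of $M_n - m_n$ to a randomly shifted Gumbel law. Having homogeneous extremes is a more precise form of this conclusion.

\subsection{Main results}
We measure dependence by the strong mixing coefficient. For $E, E' \subset E_2$ let $\alpha(E,E')$ be the supremum of $|\prob[G \cap G'] - \prob[G]\,\prob[G']|$ over events $G$ and $G'$ determined by the conductances in $E$ and in $E'$, respectively.

\begin{definition}\label{def:mixing}
The law $\prob$ is \emph{mixing with exponent} $\beta > 0$ if there is $C < \infty$ such that
\[
  \alpha(E,E') \le C\,(L/r)^C\, r^{-\beta}
\]
whenever $1 \le r \le L$ and $E, E'$ lie in a common square of side $L$ at distance at least $r$ from each other.
\end{definition}

If $\omega(e) \ge \lambda > 0$ almost surely for all $e$, then $\bar a \ge \lambda$, and we define
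\begin{equation}\label{eq:betac}
  \sigma^2 = \frac{\bar a}{\lambda}, \qquad \kappa = \sigma^2 - 1, \qquad \beta_c = 2\kappa = 2\Bigl(\frac{\bar a}{\lambda} - 1\Bigr).
\end{equation}

\begin{theorem}[Limit law above the threshold]\label{thm:main}
Suppose that Assumption~\ref{ass:law} holds, that $\omega \ge \lambda > 0$, and that $\prob$ is mixing with exponent $\beta > \beta_c$. Then $\prob$ has homogeneous extremes.
\end{theorem}

No upper bound on the conductances is required. The exponent $\beta_c$ is optimal, as the following standard model of a composite medium shows.

\begin{definition}[Boolean model]\label{def:boolean}
Let $\beta > 0$ and $\lambda, u \in (0,1)$. Let $(\mathsf{r}_z)_{z \in \Z^2}$ be i.i.d.\ radii with $\prob[\mathsf{r}_z = 0] = 1-u$ and $\prob[\mathsf{r}_z \ge r] = u\, r^{-2-\beta}$ for $r \ge 1$. Set $\omega(e) = \lambda$ if $e$ is contained in the closed Euclidean disc with centre $z$ and radius $\mathsf{r}_z$ for some $z$, and set $\omega(e) = 1$ otherwise.
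\end{definition}

To describe the leading order for all values of $\beta$, put
\begin{equation}\label{eq:theta}
  \theta =
  \begin{cases}
    1, & \beta \ge \beta_c, \\
    \sqrt{\beta/\beta_c}, & \beta_c/\sigma^2 \le \beta < \beta_c, \\
    \sigma - \sqrt{\kappa - \beta/2}, & 0 < \beta < \beta_c/\sigma^2 .
  \end{cases}
\end{equation}

\begin{theorem}[Leading order]\label{thm:leading}
\leavevmode
\begin{enumerate}[(i)]
\item Suppose that Assumption~\ref{ass:law} holds, that $\omega \ge \lambda > 0$, and that $\prob$ is mixing with exponent $\beta > 0$. Then, $\prob$-a.s.,
\[
  \limsup_{n\to\infty} \frac{\bE^\omega[M_n]}{\sqrt{\bar g}\,\log n} \le \theta + \frac1\theta .
\]
\item The Boolean model is mixing with exponent $\beta$ and attains this bound. More precisely, for $\prob$-a.e.\ $\omega$, the ratio $M_n/(\sqrt{\bar g}\log n)$ converges to $\theta + 1/\theta$ in $L^1(\bP^\omega)$.
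\end{enumerate}
In particular, the Boolean model with $\beta < \beta_c$ is a counterexample to \cite[Conjecture~1.16]{ASS25}.
\end{theorem}

\begin{remark}
(i) In the Boolean model $1/\mean[1/\omega(e)] \le \bar a \le 1$, so $\bar a \to 1$ as $u \downarrow 0$. Thus $\beta < \beta_c$ whenever $\beta < 2(1/\lambda - 1)$ and $u$ is small. Hence there are two-valued counterexamples that mix at any prescribed polynomial rate, and there are counterexamples with contrast $1/\lambda$ arbitrarily close to one. On the other hand, by Theorem~\ref{thm:main}, mixing with every exponent always suffices for conductances bounded from below.

(ii) The constant $\theta + 1/\theta$ is continuous in $\beta$ and tends to $2\sigma$ as $\beta \downarrow 0$. This limit is the leading order for the medium in which every conductance equals $\lambda$.
\end{remark}

If the conductances are not bounded from below, a single vertex can act as a trap. Our third result locates the resulting threshold for independent conductances.

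\begin{theorem}[Degenerate i.i.d.\ conductances]\label{thm:iid}
Suppose that the conductances are i.i.d.\ and satisfy Assumption~\ref{ass:law}. Let $\mu_* = \sup\{\mu \ge 0 : \mean[\me^{\mu/\omega(e)}] < \infty\}$.
\begin{enumerate}[(i)]
\item If $\mu_* > \pi\bar a/4$, then $\prob$ has homogeneous extremes.
\item If $\mu_* < \pi\bar a/4$, then there is $\varepsilon > 0$ such that, $\prob$-a.s.,
\[
  \limsup_{n \to \infty}\, \bP^\omega\bigl[M_n \ge (1+\varepsilon)\, m_n\bigr] > 0 .
\]
\end{enumerate}
\end{theorem}

Both positive results follow from a criterion that makes no reference to mixing and involves only the potential kernel of the walk.

\begin{theorem}[Criterion for homogeneous extremes]\label{thm:criterion}
Suppose that Assumption~\ref{ass:law} and the following two conditions hold.
\begin{enumerate}
\item[(K1)] For $\prob$-a.e.\ $\omega$ there are a function $\pk^\omega\colon \Z^2 \to \R$ and a number $T(\omega)$ such that $\pk^\omega(0) = 0$, $\mathcal{L}^\omega\pk^\omega = \ind_{\{0\}}$ and
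\[
  \pk^\omega(y) = \bar g\log|Sy| + T(\omega) + o(1) \qquad \text{as } |y| \to \infty .
\]
\item[(K2)] The random variable $W = \sup_{y \ne 0}\,\bigl(\pk^\omega(y) - \bar g\log|y|\bigr)_+$ satisfies $\mean[\me^{\gamma W/\bar g}] < \infty$ for some $\gamma > 2$.
\end{enumerate}
Then $\prob$ has homogeneous extremes.
\end{theorem}

The closest earlier work is that of Schweiger and Zeitouni \cite{SZ24}. They extended the framework of Ding, Roy and Zeitouni \cite{DRZ17} to fields with sparse defects. From this they deduced the convergence of the centred maximum for uniformly elliptic i.i.d.\ conductances and for Bernoulli percolation clusters of density close to one, using quantitative homogenization results such as those of \cite{DG21}. Condition (K2) is the counterpart of their Assumption~(B.1), whose near optimality they explain by a heuristic computation. They also suggest that sufficiently strong mixing should be enough while ergodicity should not, and they leave the description of the locations of the extremes aside. Theorems~\ref{thm:main} and~\ref{thm:leading} give the exact rate of mixing, Theorem~\ref{thm:iid} removes uniform ellipticity, and \eqref{eq:limit} identifies the limit with the homogeneous one up to a deterministic shift.

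For the potential kernel, the leading order $\pk^\omega(y) \sim \bar g\log|y|$ in ergodic environments is due to \cite{ADS20}. The constant in Theorem~\ref{thm:leading} is of the type found for free fields with scale-dependent variance \cite{AO16}. In our setting the variance profile is not prescribed, but is selected by the field among those that occur in the environment.

\subsection{Main ideas and methods}
The value of $\beta_c$ has a simple heuristic explanation. A region of diameter $r$ in which $\omega = \lambda$ raises the variance by $\kappa\bar g\log r$. This multiplies the probability that a given site reaches the level $m_n$ by about $r^{2\kappa}$, and mixing with exponent $\beta$ allows such regions to have density $r^{-\beta}$.

To verify (K1) and (K2) we build a test function and a unit flow that nearly satisfy Ohm's law. They are patched together from the minimizers of two dual variational problems on squares. The rate of convergence for these problems comes from the subadditivity method of Armstrong and Smart \cite{AS16}, in the form given in \cite[Chapter~2]{AKM19}, which we adapt to unbounded conductances. That the scale of homogenization inherits the exponent of mixing was shown for uniformly elliptic equations in the continuum by Armstrong and Mourrat \cite{AM16}.

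The proof of Theorem~\ref{thm:criterion} avoids the precise tail asymptotics used in \cite{DRZ17, SZ24} and transfers the theorem of Biskup and Louidor directly. By (K1), on most sites the covariance of $\varphi$ is uniformly close to that of a smoothed homogeneous DGFF plus an independent local field. As in \cite{DRZ17}, we compare the two by adding independent noise. The effect of the noise is controlled by convexity and by an a-priori bound that follows from (K2). We then translate the homogeneous field by independent random vectors in different macroscopic squares. This hardly changes the covariance, but it shows each high peak an independent, typical piece of the environment. The environment therefore contributes only i.i.d.\ marks, which shift the limiting Cox process by a constant.

\subsection{Open problems}
Our results do not determine the second order of $M_n$ in the borderline cases $\beta = \beta_c$ and $\mu_* = \pi\bar a/4$. Below the threshold we obtain only the leading order, and we expect the following.

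\begin{conjecture}
In the Boolean model with $\beta < \beta_c$, for $\prob$-a.e.\ $\omega$, the variable $(M_n - \bE^\omega[M_n])/\sqrt{\bar g}$ converges in law to a Gumbel variable of rate $2\theta$, with a random shift given by the subcritical chaos of parameter $2\theta$.
\end{conjecture}

In Section~\ref{sec:kernel} we establish (K1) and (K2) for mixing environments. In Section~\ref{sec:limit} we prove Theorem~\ref{thm:criterion} and deduce Theorems~\ref{thm:main} and~\ref{thm:iid}-(i). Section~\ref{sec:traps} contains the proofs of Theorems~\ref{thm:leading} and~\ref{thm:iid}-(ii). The letters $c, c'$ denote positive constants whose values may vary from line to line. Multiplying all conductances by a constant, we assume from now on that
\[
  \bar g = 1, \qquad\text{so that}\qquad \bar a = \frac{1}{2\pi}, \qquad \sigma^2 = \frac{1}{2\pi\lambda}, \qquad \frac{\pi\bar a}{4} = \frac18 .
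\]

\section{An expansion of the potential kernel}\label{sec:kernel}
Throughout this section we suppose that Assumption~\ref{ass:law} holds, that $\prob$ is mixing with some exponent $\beta > 0$, and that $1/\omega(e)$ has moments of all orders.

\subsection{Notation and preliminaries}
Let $\Lambda(x,r) = \{y \in \Z^2 : |y-x|_\infty \le r\}$. For $r \in \N$, the \emph{circuit} of radius $r$ around $x$ is $\{y : |y-x|_\infty = r\}$. A \emph{square of side} $\ell$ is a translate of $\{0,\dots,\ell-1\}^2$, and its \emph{interior} is the corresponding translate of $\{1,\dots,\ell-1\}^2$.

We orient each edge as $e = (x,x+e_i)$ and set $\nabla u(e) = u(x+e_i) - u(x)$. For a function $j$ on edges, $\dive j(x)$ is the net flow out of $x$, so that $\mathcal{L}^\omega u = \dive(\omega\nabla u)$. A vector $\bp \in \R^2$ is identified with the function equal to $\bp_i$ on edges of direction $e_i$. For finite $U \subset \Z^2$ let
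\[
  E(U) = \{(x,x+e_i) : x \in U,\ i = 1,2\}, \qquad \av{j}_U = \frac{1}{|U|}\sum_{e \in E(U)} j(e),
\]
and let $[j]_U \in \R^2$ be the vector with $[j]_U \cdot \bp = \av{j\bp}_U$ for all $\bp$. Mixing enters the proofs only through the following lemma.

\begin{lemma}\label{lem:averages}
For every $\beta' < \beta$ there are an even integer $t$ and constants $t', c < \infty$ with the following property. For all $\ell, N \in \N$ and every function $F$ of the conductances in $E(\{0,\dots,\ell-1\}^2)$,
\[
  \mean\biggl[\Bigl(N^{-2}\sum_{z \in \{0,\dots,N-1\}^2} F\circ\tau_{\ell z} - \mean[F]\Bigr)^t\biggr] \le c\,\|F\|_{L^{t'}(\prob)}^t\, N^{-\beta'} .
\]
\end{lemma}

\begin{proof}
We may assume that $\mean[F] = 0$ and that $N$ is large. Fix a small $\varepsilon > 0$ and sort the points $z$ by their residue modulo $\lceil N^{1-\varepsilon}\rceil + 2$. By convexity it suffices to treat the average over one class. A class has at least $c'N^{2\varepsilon}$ elements, and the corresponding edge sets lie in a square of side $2\ell N$ at mutual distance at least $\ell N^{1-\varepsilon}$.

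Expand the $t$-th power. The terms in which every index occurs at least twice contribute at most $c\|F\|_t^t N^{-\varepsilon t}$. Every other term is the covariance of one factor with the product of the others. Davydov's inequality \cite[Section~1.2]{Do94} bounds the covariance of two variables with mixing coefficient $\alpha$ by $8\alpha^{1-\varepsilon}$ times the product of their $L^{2/\varepsilon}$-norms. So each such term is at most $c\|F\|_{2t/\varepsilon}^t\,(N^{C\varepsilon - \beta(1-\varepsilon)})^{1-\varepsilon}$. Now choose first $\varepsilon$ small and then $t$ large.
\end{proof}

If $F \ge 0$ depends on the conductances in $E(\{0\})$ and has a finite moment of some order larger than one, then
\begin{equation}\label{eq:lln}
  \prob\Bigl[L^{-2}\sum_{z \in \{0,\dots,L-1\}^2} F\circ\tau_z > \mean[F] + 2\Bigr] \le c L^{-c'} .
\end{equation}
Indeed, apply the lemma to $F \wedge L^\varepsilon$ with $\varepsilon$ small, and Markov's inequality to the remainder.

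\subsection{Coarse-grained matrices}
For a square $U$ define symmetric matrices $A(U)$ and $B(U)$ by
\[
  \bp\cdot A(U)\bp = \min_f\, \av{\omega f^2}_U, \qquad \bq\cdot B(U)\bq = \min_j\, \av{j^2/\omega}_U .
\]
Here $f - \bp$ ranges over the gradients of functions supported in the interior of $U$, and $j - \bq$ ranges over the divergence-free flows supported in $E(U)$. Denote the minimizers by $f_U$ and $j_U$, and set $Y_U = f_U - j_U/\omega$. Summation by parts gives $\av{fj}_U = \bp\cdot\bq$ for all competitors, so
\begin{equation}\label{eq:J}
  J(U) := \av{\omega Y_U^2}_U = \bp\cdot A(U)\bp + \bq\cdot B(U)\bq - 2\,\bp\cdot\bq .
\end{equation}
By the first variation, $\omega f_U$ is divergence-free in the interior of $U$, and $j_U/\omega$ sums to zero along every cycle in $E(U)$. Hence $Y_U$ is, on $E(U)$, the gradient of a function that is $\mathcal{L}^\omega$-harmonic in the interior of $U$, and
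\begin{equation}\label{eq:meanY}
  [Y_U]_U = \bp - B(U)\bq .
\end{equation}

If $U$ is tiled by smaller squares of equal size, their minimizers can be glued to competitors for $U$. So $A(U)$ and $B(U)$ are at most the averages of the corresponding matrices of the tiles. In particular $|A(U)| \le \av{\omega}_U$ and $|B(U)| \le \av{1/\omega}_U$. Let $A_m$ and $B_m$ be the expectations for a square of side $2^m$. Both sequences are non-increasing, and $B_m^{-1} \le A_m$ by \eqref{eq:J}.

Moreover, $A_m \to \bar A$. Indeed, tile $\Z^2$ by squares of side $2^m$, glue the minimizers, and average over the $4^m$ translates of the tiling. This gives a bounded $F$ in \eqref{eq:Ahom}, so $\bar A \le A_m$ by convexity. Conversely, for bounded $F$ the restriction of $x \mapsto F\circ\tau_x$ to the interior of $U$ is a competitor, and the boundary edges contribute $O(2^{-m})$ in expectation. Altogether,
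\begin{equation}\label{eq:sandwich}
  B_0^{-1} \le B_m^{-1} \le \bar A \le A_m \le A_0 .
\end{equation}

\begin{prop}\label{prop:rate}
For all $m$ we have $|A_m - \bar A| + |B_m - \bar A^{-1}| \le c\,\me^{-c'\sqrt m}$.
\end{prop}

\begin{proof}
Fix a unit vector $\bp$. By \eqref{eq:sandwich} it suffices to bound the non-increasing sequence $d_m = \bp\cdot(A_m - B_m^{-1})\bp$. Let $n - m \ge 4$ be even, and set $L = 2^n$, $N = 2^{n-m}$ and $\bq = B_m^{-1}\bp$. Let $U$ be a square of side $L$ and $U'$ the concentric square of side $L/2$. We write $\|\cdot\|_s$ for the normalized $\ell^s$-norm on $U$ or on $E(U)$.

\textsc{Step 1.} Write $Y = Y_U = \nabla v$, where $v$ has mean zero on $U$. Let $\tilde Y$ be obtained by gluing the corresponding fields of the tiles of side $2^m$, and put $\Delta = \av{\omega(Y - \tilde Y)^2}_U$. By \eqref{eq:J} and the choice of $\bq$,
\[
  \mean\bigl[\av{\omega\tilde Y^2}_{U'}\bigr] = d_m, \qquad d_n \le \mean[J(U)] \le d_m .
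\]
In each of the two minimization problems, the excess energy of a competitor equals the energy of its difference from the minimizer. Hence
\begin{equation}\label{eq:Delta}
  \mean[\Delta] \le 2\bigl(d_m - \mean[J(U)]\bigr) \le 2(d_m - d_n).
\end{equation}

\textsc{Step 2.} Fix $p_1 \in (1,p)$ and $s = 2p_1/(p_1-1)$. Let $\mathcal{A}$ be the event that $\av{\omega^{p_1}}_U$ and $\av{\omega^{-s}}_U$ exceed their means by at most $2$. By \eqref{eq:lln}, $\prob[\mathcal{A}^{\mathrm c}] \le cL^{-c'}$. If $v$ is harmonic on the support of $\eta$, then
\[
  \sum_e \omega(e)\,\nabla(\eta v)(e)^2 = \sum_{e = \{x,y\}} \omega(e)\, v(x)v(y)\,\nabla\eta(e)^2 .
\]
Take $\eta$ supported well inside $U$, equal to $1$ at the endpoints of $E(U')$, and with $|\nabla\eta| \le c/L$. On $\mathcal{A}$, H\"older's inequality then gives $\av{\omega Y^2}_{U'} \le cL^{-2}\|v\|_s^2$. Also, the Sobolev--Poincar\'e inequality and H\"older's inequality give $\|v\|_{2s} \le cL\|Y\|_{2s/(s+1)} \le cL\,J(U)^{1/2}$. Interpolating between $\ell^1$ and $\ell^{2s}$ and using Young's inequality, we get on $\mathcal{A}$
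\begin{equation}\label{eq:cacc}
  \av{\omega Y^2}_{U'} \le \tfrac14 J(U) + cL^{-2}\|v\|_1^2 .
\end{equation}

\textsc{Step 3.} Tile $U$ by $N$ squares $Q$ of side $K = L/\sqrt N$. We claim that
\begin{equation}\label{eq:poincare}
  L^{-1}\|v\|_1 \le cN^{-1/2}\|Y\|_1 + \frac{c}{N}\sum_Q \bigl|[Y]_Q\bigr| .
\end{equation}
The averages of $v$ over the leftmost columns of $Q$ and of its right neighbour differ by exactly $K\,[Y]_Q\cdot e_1$, and likewise for the bottom rows in the vertical direction. By the Poincar\'e inequality, the mean deviation of $v$ on $Q$ from either of these two averages is at most $cK\av{|Y|}_Q$. Join any two squares by a horizontal and then a vertical chain. The Poincar\'e inequality is needed only at the two ends and at the corner, and averaging over the pairs of squares gives \eqref{eq:poincare}.

On $\mathcal{A}$ we have $\|Y\|_1^2 \le cJ(U)$ and $\|Y - \tilde Y\|_1^2 \le c\Delta$. Combining this with \eqref{eq:cacc} and \eqref{eq:poincare}, we obtain on $\mathcal{A}$
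\[
  \av{\omega\tilde Y^2}_{U'} \le 2\av{\omega Y^2}_{U'} + 8\Delta \le \Bigl(\frac12 + \frac cN\Bigr) J(U) + c\Delta + \frac cN\sum_Q \bigl|[\tilde Y]_Q\bigr|^2 .
\]
By \eqref{eq:meanY}, $[\tilde Y]_Q$ is an average over $N$ tiles of the centred variables $\bp - B(\cdot)\bq$, whose moments are bounded uniformly in $m$. By Lemma~\ref{lem:averages} its second moment is at most $cN^{-c'}$. The left-hand side is bounded in $L^p(\prob)$, so its expectation on $\mathcal{A}^{\mathrm c}$ is at most $cL^{-c'}$. Taking expectations and using \eqref{eq:Delta}, we find $d_m \le c(d_m - d_n) + cN^{-c'}$, that is,
\[
  d_n \le (1 - 1/c)\, d_m + 2^{-c'(n-m)} .
\]
Iterating this inequality about $\sqrt n$ times, with steps of length about $\sqrt n$, proves the claim.
\end{proof}

\subsection{Construction of the potential kernel}
For $k \ge 4$ we tile the annulus
\[
  \mathbb{A}_k = \{-2^{k+1},\dots,2^{k+1}-1\}^2 \setminus \{-2^k,\dots,2^k-1\}^2
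\]
by squares, called \emph{blocks}, whose side is the largest power of two not exceeding $2^k/k^2$. For large $k$ and a block $U$ of $\mathbb{A}_k$, the matrix $B(U)$ is at most the average of $B(\cdot)$ over its tiles of side $2^{\lfloor\sqrt k\rfloor}$. By Proposition~\ref{prop:rate}, both have expectation within $c\exp(-c'k^{1/4})$ of $\bar A^{-1}$. Lemma~\ref{lem:averages} applies to the average with $N = 2^{k - o(k)}$, and there are at most $ck^4$ blocks. Hence, for every $\beta' < \beta$,
\begin{gather}
  \mean\bigl[|B(U) - \bar A^{-1}|\bigr] \le ck^{-2}, \label{eq:Bmean}\\
  \prob\bigl[B(U) \le \bar A^{-1} + k^{-2}\,\mathrm{Id} \text{ for all blocks } U \text{ of } \mathbb{A}_k\bigr] \ge 1 - c\,2^{-\beta' k}. \label{eq:Btail}
\end{gather}

Let $w_0(y) = \log|Sy|$ for $y \neq 0$, and $w_0(0) = 0$. The continuum vector field $\bar A\nabla w_0(y) = \bar a\,y/|Sy|^2$ is divergence-free away from the origin and has unit flux around it. Let $I_0(e)$ be its flux through the edge dual to $e$, so that $\dive I_0 = \ind_{\{0\}}$. For a block $U$, let $\bp_U$ be the continuum gradient of $w_0$ at the centre of $U$, let $\bq_U = \bar A\bp_U$, and let $f_U, j_U$ be the minimizers for these vectors. Define a function $w$ and a flow $I$ by
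\[
  \nabla w = \nabla w_0 + f_U - \bp_U, \qquad I = I_0 + j_U - \bq_U \qquad \text{on } E(U),
\]
with $w = w_0$ outside the interiors of the blocks and $I = I_0$ on the remaining edges. Then $\dive I = \ind_{\{0\}}$. By the maximum principle, $|w - w_0| \le ck^{-2}$ on $\mathbb{A}_k$.

For a block $U$ of $\mathbb{A}_k$ we have $|\bp_U| \le c2^{-k}$, and $|\nabla w - f_U| + |I - j_U| \le c2^{-k}k^{-2}$ on $E(U)$. The energies of $f_U$ and $j_U$ are at most those of $\bp_U$ and $\bq_U$. Therefore, by the Cauchy--Schwarz inequality,
\begin{align}
  \av{I^2/\omega}_U &= \bq_U\cdot B(U)\bq_U + O\bigl(4^{-k}k^{-2}\av{1/\omega}_U\bigr), \label{eq:Ienergy}\\
  \av{I\,\nabla w}_U &= \bq_U\cdot\bar A^{-1}\bq_U + O\bigl(4^{-k}k^{-2}\av{\omega + 1/\omega}_U\bigr). \label{eq:Ipair}
\end{align}

\begin{prop}\label{prop:expansion}
Condition \textup{(K1)} holds.
\end{prop}

\begin{proof}
\textsc{Step 1.} Let $\varrho = I - \omega\nabla w$. By \eqref{eq:J} and Proposition~\ref{prop:rate}, the sum of $\varrho^2/\omega$ over $E(\mathbb{A}_k)$ has expectation at most $ck^{-2}$. Using also \eqref{eq:Bmean}, \eqref{eq:Ienergy} and \eqref{eq:Ipair}, we see that $\prob$-a.s.
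\begin{equation}\label{eq:summable}
  \sum_e \frac{\varrho(e)^2}{\omega(e)} < \infty, \qquad \sum_{\text{blocks } U}\, \Bigl|\sum_{e \in E(U)} \bigl(I^2/\omega - I\,\nabla w\bigr)(e)\Bigr| < \infty .
\end{equation}
By the ergodic theorem, $\av{\omega + 1/\omega}_{\mathbb{A}_k}$ is a.s.\ bounded in $k$. Hence so are the sums of $I^2/\omega$ and of $\omega(\nabla w)^2$ over $E(\mathbb{A}_k)$. Fix such an $\omega$.

Let $\nabla v$ be the orthogonal projection of $\varrho/\omega$, in $\ell^2(E_2,\omega)$, onto the closure of the gradients of finitely supported functions. Then $I' = \omega\nabla v - \varrho$ is a divergence-free flow of finite energy. As $\omega\nabla(w+v) = I + I'$, we have $\mathcal{L}^\omega(w+v) = \ind_{\{0\}}$. It remains to show that $v$ has a finite limit at infinity.

\textsc{Step 2.} Let $v_k$ be the average of $v$ on $\mathbb{A}^*_k = \mathbb{A}_{k-1} \cup \mathbb{A}_k \cup \mathbb{A}_{k+1}$. Since $v$ has finite energy, the Poincar\'e and Cauchy--Schwarz inequalities give
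\[
  2^{-k}\sum_{E(\mathbb{A}_k^*)}|\nabla v| + 4^{-k}\sum_{\mathbb{A}_k^*}|v - v_k| \longrightarrow 0 .
\]
Fix $\varepsilon \in (0,1/8)$ and let $2^k \le |x|_\infty \le 2^{k+1}$. Averaging over the radius, we find a circuit around $x$, of radius between $\varepsilon2^k$ and $\varepsilon2^{k+1}$, on which $\max|v - v_k| = o(1)$, uniformly in $x$. Inside this circuit $w + v$ is harmonic, and $w$ oscillates by at most $c\varepsilon + o(1)$. Since $\varepsilon$ is arbitrary, the maximum principle yields
\begin{equation}\label{eq:uniform}
  \max\bigl\{|v(x) - v_k| : 2^k \le |x|_\infty \le 2^{k+1}\bigr\} \longrightarrow 0 .
\end{equation}

\textsc{Step 3.} Let $\eta_k(x) = (2 - 2^{-k}|x|_\infty)_+ \wedge 1$. On edges we interpret a function of the vertices as the mean of its values at the two endpoints. Summation by parts gives
\begin{align*}
  \sum_e \eta_k\, I\,\nabla v &= v_k - v(0) - \sum_e (v - v_k)\, I\,\nabla\eta_k, \\
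  \sum_e \eta_k\, I'\,\nabla w &= -\sum_e (w - k\log 2)\, I'\,\nabla\eta_k .
\end{align*}
By the Cauchy--Schwarz inequality, $\sum_e|I\nabla\eta_k|$ is bounded and $\sum_e|I'\nabla\eta_k| \to 0$. So, by \eqref{eq:uniform}, the first expression is $v_k - v(0) + o(1)$, and the second is $o(1)$. Now multiply the identity
\[
  I\,\nabla v = I'\,\nabla w + \varrho\,\nabla v - \varrho^2/\omega + \bigl(I^2/\omega - I\,\nabla w\bigr)
\]
by $\eta_k$ and sum over the edges. The second and third terms on the right are absolutely summable. The sum of the last term converges as $k \to \infty$ by \eqref{eq:summable}, because $\eta_k$ varies by at most $ck^{-2}$ on each block of $\mathbb{A}_k^*$ and is constant on all other blocks. Hence $v_k$ converges, and \eqref{eq:uniform} completes the proof.
\end{proof}

\subsection{Upper bounds and exponential moments}
By the maximum principle, the function in (K1) is unique and non-negative. We write $\pk_x(y) = \pk^{\tau_x\omega}(y-x)$ and $W_x = W(\tau_x\omega)$. For finite $U$ and $y \in U$,
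\begin{equation}\label{eq:green}
  g_U(x,y) = \mathrm{E}^\omega_y\bigl[\pk_x(X_{\tau_U})\bigr] - \pk_x(y),
\end{equation}
because both sides solve the same Dirichlet problem in $y$. For $0 \le s < t$, the function $u = (\pk_x \vee s) \wedge t$ equals $t$ outside a finite set, so
\begin{equation}\label{eq:levels}
  \sum_e \omega\,(\nabla u)^2 \le \sum_e \omega\,\nabla u\,\nabla\pk_x = t - s .
\end{equation}

\begin{lemma}\label{lem:osc}
If $|y-x|_\infty = r \ge 1$, then
\[
  \pk_x(y) \le g_{\Lambda(x,2r)}(x,x) + r^{-2}\sum_{e \subset \Lambda(x,2r)}\omega(e)^{-1}.
\]
\end{lemma}

\begin{proof}
Let $t = \pk_x(y)$, and let $s$ be the minimum of $\pk_x$ on the circuit of radius $2r$ around $x$. By \eqref{eq:green}, $s \le g_{\Lambda(x,2r-1)}(x,x)$, so we may assume $t > s$. By the maximum principle, $y$ is joined to infinity within $\{\pk_x \ge t\}$, and the circuit of radius $2r$ is joined to $x$ within $\{\pk_x \le s\}$. Thus the function $u$ in \eqref{eq:levels} takes both values $s$ and $t$ on every circuit around $x$ of radius between $r$ and $2r$. Hence
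\[
  r(t-s) \le \sum_{e \subset \Lambda(x,2r)}|\nabla u(e)| \le (t-s)^{1/2}\Bigl(\sum_{e \subset \Lambda(x,2r)}\omega(e)^{-1}\Bigr)^{1/2}. \qedhere
\]
\end{proof}

Let $\iota_x(e)$ be the flux of the vector field $(z-x)/(2\pi|z-x|^2)$ through the edge dual to $e$. This is a unit flow from $x$ to infinity. A dual edge subtends an angle of at most $\pi/2$ at $x$, and comparing the sum with an integral, we get
\begin{equation}\label{eq:iota}
  |\iota_x(e)| \le \frac14, \qquad \sum_{e \subset \Lambda(x,r)}\iota_x(e)^2 \le \frac{\log r}{2\pi} + c .
\end{equation}

\begin{prop}\label{prop:upper}
There is a random power of two $\mathcal{R}$, with $\prob[\mathcal{R} > r] \le c(\beta')\,r^{-\beta'}$ for all $\beta' < \beta$, such that the following holds. For every power of two $r \ge \mathcal{R}$, every $x \in \Lambda(0,r)$ and every $y \in \Z^2$,
\begin{equation}\label{eq:upper}
  \pk_x(y) \le \sum_{e \subset \Lambda(x,4r)}\frac{\iota_x(e)^2}{\omega(e)} + \log_+\frac{|y-x|}{r} + c .
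\end{equation}
\end{prop}

\begin{proof}
Call $k$ \emph{regular} if the event in \eqref{eq:Btail} occurs and $\av{1/\omega}_{\Lambda(0,2^{k+3})}$ is at most twice its mean. Let $\mathcal{R} = 2^{k_0}$, where $k_0 \ge 4$ is minimal such that all $k \ge k_0$ are regular. The tail bound follows from \eqref{eq:Btail} and Lemma~\ref{lem:averages}.

The sum of $|U|\,\bq_U\cdot\bar A^{-1}\bq_U$ over the blocks of $\mathbb{A}_k$ is a Riemann sum, with error at most $ck^{-2}$, for the integral of $\bar a/|Sy|^2$ over a dyadic annulus. This integral equals $\log 2$. So \eqref{eq:Ienergy} gives, for regular $k$,
\begin{equation}\label{eq:annulus}
  \sum_{E(\mathbb{A}_k)} I^2/\omega \le \log 2 + ck^{-2}.
\end{equation}

The two vector fields that define $\iota_x$ and $I_0$ have the same flux through the boundary of $[-2r,2r]^2$. Outside this square their difference therefore has a single-valued stream function. Cutting it off, we obtain a vector field, divergence-free away from $x$, that equals the first field in $[-2r,2r]^2$, equals the second outside $[-3r,3r]^2$, and is bounded by $c/r$ in between. Take its fluxes through the dual edges, and add $j_U - \bq_U$ in the blocks of all $\mathbb{A}_k$ with $2^k \ge 4r$. This is a unit flow from $x$ that coincides with $I$ on those annuli. By Thomson's principle and \eqref{eq:annulus}, for $r' \ge r$,
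\[
  g_{\Lambda(x,2r')}(x,x) \le \sum_{e \subset \Lambda(x,4r)}\frac{\iota_x(e)^2}{\omega(e)} + \log\frac{r'}{r} + c .
\]
Lemma~\ref{lem:osc} and regularity now give \eqref{eq:upper} for $|y-x|_\infty \ge r$. The remaining case follows since $\pk_x$ is subharmonic.
\end{proof}

\begin{coro}\label{cor:K2}
\leavevmode
\begin{enumerate}[(i)]
\item If $\omega \ge \lambda$, then $W_x \le \kappa\log r + c$ for all powers of two $r \ge \mathcal{R}$ and all $x \in \Lambda(0,r)$. In particular, \textup{(K2)} holds if $\beta > \beta_c$.
\item If the conductances are i.i.d.\ with $\mu_* > 1/8$, then \textup{(K2)} holds.
\end{enumerate}
\end{coro}

\begin{proof}
(i) For $|y-x| \ge r$, the bounds \eqref{eq:iota} and \eqref{eq:upper} give $\pk_x(y) - \log|y-x| \le \kappa\log r + c$. For $0 < |y-x| < r$, Lemma~\ref{lem:osc} and Thomson's principle for the flow $\iota_x$ give $\pk_x(y) \le \sigma^2\log|y-x| + c$, which implies the same bound. Thus $\mean[\me^{\gamma W}] \le c\,\mean[\mathcal{R}^{\gamma\kappa}]$, and this is finite if $\gamma\kappa < \beta$.

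(ii) Fix $\mu \in (1/8,\mu_*)$ and set $\Xi_r = \sum_{e \subset \Lambda(0,4r)}\iota_0(e)^2/\omega(e)$. Since $16\,\iota_0(e)^2 \le 1$, independence, Jensen's inequality and \eqref{eq:iota} give
\[
  \mean\bigl[\me^{16\mu\,\Xi_r}\bigr] \le \prod_{e \subset \Lambda(0,4r)}\mean\bigl[\me^{\mu/\omega(e)}\bigr]^{16\,\iota_0(e)^2} \le c\,r^c .
\]
By \eqref{eq:upper}, $W \le \Xi_{\mathcal{R}} + c$. For $2 < \gamma < 16\mu$, H\"older's inequality yields
\[
  \mean[\me^{\gamma W}] \le c\sum_k 2^{ck}\,\prob[\mathcal{R} = 2^k]^{1 - \gamma/(16\mu)} .
\]
The sum is finite because an i.i.d.\ law is mixing with every exponent.
\end{proof}

\section{Limit theorem for the maximum}\label{sec:limit}
In this section we prove Theorem~\ref{thm:criterion}, and $\gamma > 2$ is the exponent in (K2). We use the Sudakov--Fernique inequality in the following form \cite[Theorem~2.2.3]{AT07}. If two Gaussian vectors $\psi$ and $\psi'$ have the same mean and $\Var[\psi_x - \psi_y] \le \Var[\psi'_x - \psi'_y]$ for all $x,y$, then $\bE[\max\psi] \le \bE[\max\psi']$. By $(\mathsf{N}_x)$ we always denote i.i.d.\ standard normal variables, independent of everything else.

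\subsection{An a-priori bound and a comparison inequality}
For a centred Gaussian field $\psi$ indexed by a finite set $\mathcal{I} \subset \Z^2$, a bounded, uniformly continuous $f\colon\R^2 \to \R$ and $t \in \R$, set
\[
  \Psi_n(\psi;f,t) = \bE\Bigl[\Bigl(\max_{x \in \mathcal{I}}\bigl(\psi_x + f(x/n)\bigr) - m_n - t\Bigr)_+\Bigr].
\]
This is the expected maximum of a Gaussian vector with one additional coordinate equal to zero. So it does not decrease if all variances and all variances of increments are increased. For $K \ge 1$ we call $\psi$ \emph{$K$-admissible} if $\mathcal{I} \subset \Lambda(0,Kn)$ and there are numbers $v_x \ge 0$ with $\sum_{x \in \mathcal{I}}\me^{\gamma v_x} \le Kn^2$ and
\[
  \Var[\psi_x] \le \log n + v_x, \qquad \Var[\psi_x - \psi_y] \le 2\log|x-y| + v_x + v_y \quad (x \ne y).
\]

\begin{lemma}\label{lem:admissible}
Under the assumptions of Theorem~\ref{thm:criterion} there is $K$ such that, $\prob$-a.s., $\varphi$ is $K$-admissible for all large $n$.
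\end{lemma}

\begin{proof}
By \eqref{eq:green}, $\Var[\varphi_x] \le \log n + W_x + c$. For the field on a finite set $U \supset D_n$, the same identity shows that the increment between $x$ and $y$ has variance
\[
  \pk_x(y) + \pk_y(x) + (\mathrm{E}^\omega_x - \mathrm{E}^\omega_y)\bigl[(\pk_x - \pk_y)(X_{\tau_U})\bigr].
\]
This variance increases with $U$. The last term vanishes as $U \uparrow \Z^2$, since $\pk_x - \pk_y$ has a limit at infinity. Hence $\Var[\varphi_x - \varphi_y] \le 2\log|x-y| + W_x + W_y$. Now take $v_x = W_x + c$, and use (K2) and the ergodic theorem.
\end{proof}

\begin{lemma}\label{lem:apriori}
Let $K \ge 1$. The following hold for all large $n$ and all $K$-admissible $\psi$.
\begin{enumerate}[(i)]
\item $\Psi_n(\psi;0,t) \le c\,\me^{-t/2}$ for $t \ge 0$, where $c = c(\gamma,K)$.
\item For $t \in \R$ and $\varepsilon > 0$ there is $\delta = \delta(\gamma,K,t,\varepsilon) > 0$ such that $\Psi_n(\psi;0,t) \le \varepsilon$ whenever $|\mathcal{I}| \le \delta n^2$.
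\end{enumerate}
\end{lemma}

\begin{proof}
Place $\mathcal{I}$ in a square of side $2^k \in (4Kn, 8Kn]$. Attach independent centred normal variables of variance $\log 2$ to its dyadic subsquares of generations $1,\dots,k$. Let $\mathsf{b}_x(j)$ be the sum of the first $j$ variables attached to squares containing $x$. Then $\Var[\mathsf{b}_x(k) - \mathsf{b}_y(k)] \ge 2\log|x-y|_\infty$. By the Sudakov--Fernique inequality it therefore suffices to treat the field $\mathsf{b}_x(k) + G_x$, where $G_x = \sqrt{v_x + 1}\,\mathsf{N}_x$. We may also replace $m_n$ by $m = m_{2^k}$.

We use the following ballot estimate, which goes back to \cite{Br78}, see \cite[Section~2]{BDZ16b}. For a centred Gaussian random walk $(\mathsf{s}_i)$ with steps of variance $\log 2$, and for $a \ge 1$ and $z \le a-1$,
\begin{equation}\label{eq:ballot}
  \bP\Bigl[\mathsf{s}_i \le a + 3\log\bigl(1 + i \wedge (j-i)\bigr) \text{ for } i \le j,\ \ \mathsf{s}_j \in [z,z+1]\Bigr] \le \frac{c\,a\,(1+a-z)}{j^{3/2}} .
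\end{equation}
Put $\alpha = m/(k\log 2) \in [1,2]$, $\bar{\mathsf{b}}_x(j) = \mathsf{b}_x(j) - jm/k$ and $l_j = 3\log(1 + j \wedge (k-j))$. Up to time $j$, the law of $\bar{\mathsf{b}}_x$ has density
\[
  \exp\bigl(-\alpha\mathsf{s}_j - \tfrac12 j\alpha^2\log 2\bigr) \le 4^{-j}k^{3j/(2k)}\me^{-\alpha\mathsf{s}_j} \le c\,4^{-j}j^{3/2}\me^{-\alpha\mathsf{s}_j}
\]
with respect to the law of $\mathsf{s}$. Also $l_i \le l_j + 3\log(1 + i \wedge (j-i))$ for $i \le j$. Hence, for $b \ge 1$ and $a = (b + l_j) \vee (z+1)$, the estimate \eqref{eq:ballot} gives
\begin{equation}\label{eq:barrier}
  \bP\bigl[\bar{\mathsf{b}}_x(i) \le b + l_i \text{ for } i < j,\ \bar{\mathsf{b}}_x(j) \in [z,z+1]\bigr] \le c\,4^{-j}a\,(1+a-z)\,\me^{-\alpha z}.
\end{equation}

Summing \eqref{eq:barrier} over the $4^j$ squares of generation $j$ and over $z \in b + l_j + \N_0$, we see that some path crosses the barrier $b + l_j$ with probability at most $c\sum_j (b+l_j)\me^{-b-l_j} \le cb\,\me^{-b}$. Next fix $\gamma' \in (2,\gamma)$ and let $s \le b$. By \eqref{eq:barrier} with $j = k$, the probability that the path of $x$ stays below the barrier and $\bar{\mathsf{b}}_x(k) + G_x > s$ is at most
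\[
  c\,4^{-k}b\,(1+b-s)\,\me^{-\alpha s}\,\bE\bigl[(1 + (G_x)_+)\,\me^{2(G_x)_+}\bigr] \le c\,4^{-k}b\,(1+b-s)\,\me^{-\alpha s}\,\me^{\gamma' v_x}.
\]
Summing over $x$ and using H\"older's inequality, we obtain
\[
  \bP\Bigl[\max_{x \in \mathcal{I}}\bigl(\mathsf{b}_x(k) + G_x\bigr) > m + s\Bigr] \le cb\,\me^{-b} + c\,\bigl(|\mathcal{I}|/n^2\bigr)^{1-\gamma'/\gamma}\, b\,(1+b-s)\,\me^{-\alpha s}.
\]
Take $b = s_+ + b_0$ and integrate over $s \ge t$. The choice $b_0 = 1$ gives (i). Choosing first $b_0$ large and then $\delta$ small gives (ii).
\end{proof}

Deleting a set $\mathcal{I}'$ of indices lowers $\Psi_n(\psi;f,t)$ by at most $\Psi_n(\psi|_{\mathcal{I}'};0,t - \|f\|_\infty)$. Thus, by part (ii), sets of small density can be discarded.

\begin{lemma}\label{lem:compare}
Let $\psi$ and $\psi'$ be $K$-admissible fields on the same index set whose covariances differ by at most $\varepsilon \le 1/2$ in every entry. Then, for large $n$ and with $c = c(\gamma,K)$,
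\[
  \bigl|\Psi_n(\psi;f,t) - \Psi_n(\psi';f,t)\bigr| \le \sqrt{2\varepsilon}\,\bigl(c + \|f\|_\infty + |t|\bigr).
\]
\end{lemma}

\begin{proof}
The function $\phi(s) = \Psi_n(\psi' + s\mathsf{N};f,t)$ is convex and non-negative. The field $\psi' + \mathsf{N}$ is $\me^\gamma K$-admissible, so $\phi(1) \le c + \|f\|_\infty + |t|$ by Lemma~\ref{lem:apriori}-(i). By the Sudakov--Fernique inequality and convexity,
\[
  \Psi_n(\psi;f,t) \le \phi(\sqrt{2\varepsilon}) \le \phi(0) + \sqrt{2\varepsilon}\,\phi(1).
\]
Now exchange the roles of $\psi$ and $\psi'$.
\end{proof}

\subsection{Approximation by a homogeneous field}
Let $V = SD$ and $V_n = \{y \in \Z^2 : \dist_\infty(y/n, V^{\mathrm c}) > 1/n\}$. Let $h$ be the DGFF on $V_n$ with all conductances equal to $1/(2\pi)$. It is admissible with constant weights $v_x$. By the classical form of \eqref{eq:green}, see \cite[Chapter~4]{LL10}, and Donsker's theorem,
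\begin{equation}\label{eq:covh}
  \Cov[h_y,h_{y'}] = \log n + H(y/n,y'/n) - \pk^\circ(y-y') + o(1),
\end{equation}
uniformly for $y/n$ and $y'/n$ in compact subsets of $V$. Here $\pk^\circ$ is the homogeneous potential kernel, shifted by a constant so that $\pk^\circ(y) - \log|y| \to 0$. Further, $H(u,u')$ is the integral of $\log|\cdot - u'|$ against the harmonic measure of $V$ seen from $u$. The function $H$ is symmetric and smooth on $V \times V$.

Call $y$ a \emph{peak} if $h_y \ge h_{y'}$ whenever $|y - y'| \le \sqrt n$. Its \emph{height} is $h_y - m_n$ and its \emph{shape} is the function $h_y - h_{y+\cdot}$ on $\Z^2$.

\begin{theorem}[{\cite[Theorem~2.1]{BL18}, \cite[Theorem~1.1]{DZ14}; see also \cite[Lecture~9]{Bi20}}]\label{thm:BL}
\leavevmode
\begin{enumerate}[(i)]
\item There are a finite random measure $Z^V$ on $V$, which a.s.\ charges every non-empty open set, and a probability measure $\nu$ on $[0,\infty)^{\Z^2}$, with the following property. The point process of the rescaled positions, heights and shapes of the peaks converges in law to a Cox process with intensity $Z^V(\md u)\otimes\me^{-2s}\md s\otimes\nu$.
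\item For every $s$, the probability that there are $y,y'$ with $r \le |y-y'| \le n/r$ and $h_y \wedge h_{y'} \ge m_n - s$ tends to zero as $n \to \infty$ and then $r \to \infty$.
\end{enumerate}
\end{theorem}

Fix $\varepsilon \in (0,1/100)$ and a non-empty finite union $D' \subset D$ of closed dyadic squares. For $R \in \N$, the grid $\mathbb{G} = (R\Z\times\R) \cup (\R\times R\Z)$ cuts the plane into open \emph{cells}. Let $\xi$ be the sum of independent inhomogeneous DGFFs on the cells, independent of $h$. For $x \notin \mathbb{G}$ let $\varpi_x$ be the exit distribution from the cell of $x$ of a Brownian motion with covariance matrix $2\bar A$ started at $x$. Put $S_R = R^{-1}\lfloor RS\rfloor$, rounding each entry, and let $\pi_x$ be the image of $\varpi_x$ under $z \mapsto \lfloor S_Rz\rfloor$. Given an event $\mathcal{G} \subset \Omega$, define
\[
  \Gamma = \bigl\{x \in \Z^2 : \dist(x,\mathbb{G}) \ge \varepsilon R,\ \tau_x\omega \in \mathcal{G}\bigr\}, \qquad \Gamma_n = \Gamma \cap nD',
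\]
and
\begin{equation}\label{eq:chi}
  \chi_x = \sum_y \pi_x(y)\,h_y + \xi_x, \qquad x \in \Gamma_n .
\end{equation}

\begin{lemma}\label{lem:cov}
For every sufficiently large $R$ there is an event $\mathcal{G} \subset \{W \le R\}$ with $\prob[\mathcal{G}] \ge 1 - \varepsilon$ such that, $\prob$-a.s., for all large $n$,
\[
  \max_{x,y \in \Gamma_n}\bigl|g_{D_n}(x,y) - \Cov[\chi_x,\chi_y]\bigr| \le \varepsilon .
\]
The same holds with $D_n + z$ in place of $D_n$, for any fixed $z \in \Z^2$.
\end{lemma}

\begin{proof}
Let $D'' \subset D$ be a compact neighbourhood of $D'$. Consider the domains $O = D - u$ with $u \in D''$, and $O = (0,1)^2 - u$ with $u \in [\varepsilon,1-\varepsilon]^2$. Let $\Delta_N(\omega)$ be the supremum over these $O$ of the Wasserstein distance between the law of $X_{\tau_{NO}}/N$, for the walk started at $0$, and the exit distribution from $O$ of the limiting Brownian motion. Brownian motion leaves a Lipschitz domain and its closure at the same time. Hence the exit position is continuous, jointly in $u$ and the path, at almost every Brownian path. By the quenched invariance principle and compactness, $\Delta_N \to 0$ almost surely.

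For $\varepsilon' > 0$ let $\mathcal{G}$ be the event that $W \le R$, that $\Delta_N \le \varepsilon'$ for all $N \ge R$, and that $|\pk^\omega(z) - \log|Sz| - T| \le \varepsilon'$ for $|z| \ge \varepsilon R$. Its probability tends to one as $R \to \infty$. Let $x,y \in \Gamma_n$, and let $U$ be the cell of $y$. By \eqref{eq:green},
\[
  g_{D_n}(x,y) - \Cov[\xi_x,\xi_y] = \mathrm{E}^\omega_y\bigl[\pk_x(X_{\tau_{D_n}})\bigr] - \mathrm{E}^\omega_y\bigl[\pk_x(X_{\tau_U})\bigr].
\]
Both exit points are at distance at least $\varepsilon R$ from $x$. We may therefore replace $\pk_x$ by $\log|S(\cdot - x)|$, as the constant $T(\tau_x\omega)$ cancels. This function has Lipschitz constant $O(1/n)$ outside $nD$ and $O(1/R)$ on $\mathbb{G}$. With constants depending on $\varepsilon$ and $D'$, the right-hand side thus equals
\begin{equation}\label{eq:binding}
  \log n + H(Sx/n,Sy/n) - \int\log|S(z'-x)|\,\varpi_y(\md z') + O(\varepsilon').
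\end{equation}
For $D_n + z$ the same holds up to an error that vanishes as $n \to \infty$.

We now apply \eqref{eq:covh} to the first term in \eqref{eq:chi}. The difference
\[
  \pk^\circ\bigl(\lfloor S_Rz\rfloor - \lfloor S_Rz'\rfloor\bigr) - \log|S(z-z')|
\]
is bounded in absolute value by $c + \log_+(1/|z-z'|)$, and it tends to zero uniformly as $R$ and $|z-z'|$ tend to infinity. By comparison with a half-plane, $\varpi_x$ has density at most $c/(\varepsilon R)$ with respect to arc length. So the integral of this difference against $\varpi_x\otimes\varpi_y$ tends to zero as $R \to \infty$, uniformly in $x,y \in \Gamma$. For $z' \in \mathbb{G}$, optional stopping gives $\int\log|S(z-z')|\,\varpi_x(\md z) = \log|S(x-z')|$. Since $S_R \to S$, it follows that $\Cov[\chi_x,\chi_y] - \Cov[\xi_x,\xi_y]$ is also given by \eqref{eq:binding} when $R$ and then $n$ are large. It remains to choose $\varepsilon'$ small.
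\end{proof}

Let $\Upsilon(t) = \int_t^\infty(1 - \exp(-\me^{-2s}))\,\md s$. If $\bP[M \le s] = \exp(-a\,\me^{-2s})$ for all $s$, then $\bE[(M-t)_+] = \Upsilon(t - \frac12\log a)$.

\begin{prop}\label{prop:hybrid}
Let $R$ be large and let $\mathcal{G}$ be as in Lemma~\ref{lem:cov}. For $\prob$-a.e.\ $\omega$ there is $C(\omega) \in (0,\infty)$ such that, for all $f$ and $t$,
\[
  \lim_{n \to \infty}\Psi_n(\chi;f,t) = \bE\biggl[\Upsilon\biggl(t - \frac12\log\Bigl(C(\omega)\int_{S_RD'}\me^{2f(S_R^{-1}u)}\,Z^V(\md u)\Bigr)\biggr)\biggr].
\]
\end{prop}

\begin{proof}
\textsc{Step 1.} We first randomize the position of $h$. Let $L$ be a large power of two, so that $D'$ is a union of dyadic squares $Q$ of side $1/L$. Let $Q^\circ$ be the set of points of $Q$ at distance at least $L^{-2}$ from its boundary. Let the vectors $\mathsf{U}_Q$ be independent and uniform on $\Lambda(0,n/L^3)$, and set
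\[
  \chi'_x = \sum_y\pi_x(y)\,h_{y + \mathsf{U}_Q} + \xi_x, \qquad x \in \Gamma \cap nQ^\circ .
\]
Condition on the vectors $\mathsf{U}_Q$. By \eqref{eq:covh}, the covariances of $\chi'$ and $\chi$ differ by at most $c/L + o(1)$. Indeed, within one square the argument of $\pk^\circ$ is unchanged, and between different squares it changes by a relative amount $O(1/L)$. By Lemmas~\ref{lem:admissible} and~\ref{lem:cov}, both fields are admissible, uniformly in $L$. The omitted sites have density $O(1/L)$. Hence, by Lemmas~\ref{lem:apriori}-(ii) and~\ref{lem:compare},
\[
  \lim_{L \to \infty}\limsup_{n \to \infty}\,\bigl|\Psi_n(\chi;f,t) - \Psi_n(\chi';f,t)\bigr| = 0,
\]
where the second term now includes the average over the $\mathsf{U}_Q$. Let $M' = \max_x(\chi'_x + f(x/n)) - m_n$. By Lemma~\ref{lem:apriori}-(i) it suffices to find the limit of $\bP[M' \le t]$ for each $t$.

\textsc{Step 2.} Next we localize the maximum. The variance of $\xi$ is bounded on $\Gamma$, because $W \le R$ on $\mathcal{G}$. So, given the $\mathsf{U}_Q$, the field $\chi' + \xi$ is admissible with a constant that does not depend on $L$. By Lemma~\ref{lem:apriori}-(i), $\max(\chi' + \xi) \le m_n + s/2$ with probability close to one when $s$ is large. On this event, if $\chi'_x + f(x/n) > m_n + t$ and $s$ is large, then
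\[
  \sum_y\pi_x(y)\,h_{y+\mathsf{U}_Q} = 2\chi'_x - (\chi'_x + \xi_x) \ge m_n - s .
\]
Thus $h \ge m_n - s$ at some site within distance $cR$ of $S_Rx + \mathsf{U}_Q$.

Let $y_1,y_2,\dots$ be the peaks of height at least $-s$, and let $\mathsf{c}_1,\mathsf{c}_2,\dots$ be their shapes. In what follows we let $n$, $L$, $r$ and $s$ tend to infinity in this order. By Theorem~\ref{thm:BL}-(ii), with probability tending to one, every $x$ as above satisfies $|S_Rx + \mathsf{U}_Q - y_j| \le r$ for some $j$, and the points $u_j = S_R^{-1}y_j/n$ lie in distinct dyadic squares $Q_j$ of side $1/L$. By Lemma~\ref{lem:apriori}-(ii) applied to $h$, we may also assume that $\dist(u_j,\partial Q_j) \ge 2L^{-2}$ for all $j$. For $y \in \Z^2$ and a shape $\mathsf{c}$ define
\[
  \Theta_r(y,\mathsf{c}) = \max\Bigl\{\xi_x - \sum_{y'}\pi_x(y')\,\mathsf{c}(y'-y) \,:\, x \in \Gamma,\ |S_Rx - y| \le r\Bigr\} \in [-\infty,\infty).
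\]
Then, with probability tending to one, $M' \le t$ holds if and only if
\begin{equation}\label{eq:marks}
  h_{y_j} - m_n + f(u_j) + \Theta_r(y_j - \mathsf{U}_{Q_j},\mathsf{c}_j) \le t + o(1) \qquad \text{for all $j$ with } u_j \in D',
\end{equation}
where the error $o(1)$ comes from the modulus of continuity of $f$.

\textsc{Step 3.} Given $h$, the variables $\Theta_r$ in \eqref{eq:marks} are independent, since they involve different vectors $\mathsf{U}_Q$ and disjoint sets of cells. The matrix $RS_R$ has integer entries. So, for $z \in \Z^2$, the law of $\Theta_r(y + RS_Rz,\mathsf{c})$ in the environment $\omega$ is the law of $\Theta_r(y,\mathsf{c})$ in the environment $\tau_{Rz}\omega$.

Apply the ergodic theorem for the action $(\tau_{Rz})_{z \in \Z^2}$ to the distribution functions of these variables, separately for each residue class of $y$ modulo $RS_R\Z^2$. For bounded functions the averages converge on dilates of all rectangles with rational corners, and hence uniformly over translates by $O(n)$ of a dilated parallelogram. Moreover, $\Theta_r$ is $1$-Lipschitz in finitely many coordinates of $\mathsf{c}$, so countably many shapes suffice. We conclude that, $\prob$-a.s., the law of $\Theta_r(y - \mathsf{U}_Q,\mathsf{c})$ converges as $n \to \infty$, uniformly in $y \in V_n$ and locally uniformly in $\mathsf{c}$. The limit is continuous in $\mathsf{c}$ and depends neither on $y$ nor on $L$. Let $\Theta_r$ have this limiting law with $\mathsf{c}$ sampled from $\nu$.

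By Theorem~\ref{thm:BL}-(i) and the marking theorem for Poisson processes, as $n \to \infty$ and $L \to \infty$ the probability of \eqref{eq:marks} tends to
\[
  \bE\biggl[\exp\Bigl(-\int_{S_RD'}Z^V(\md u)\int_{-s}^\infty\me^{-2s'}\,\bP\bigl[s' + f(S_R^{-1}u) + \Theta_r > t\bigr]\,\md s'\Bigr)\biggr].
\]
The variables $\Theta_r$ are stochastically increasing in $r$. By monotone convergence the inner integral tends, as $r,s \to \infty$, to $C(\omega)\exp(2f(S_R^{-1}u) - 2t)$, where $C(\omega) = \frac12\lim_r\bE[\me^{2\Theta_r}]$. This constant is positive because $\Gamma$ has positive density, and it is finite by Lemma~\ref{lem:apriori}-(i).
\end{proof}

\subsection{Proof of the limit theorem}
\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
\textsc{Step 1.} Choose $\varepsilon_i \downarrow 0$, sets $D_i'$ whose interiors increase to $D$, and large $R_i \to \infty$ as in Lemma~\ref{lem:cov}. Let $\chi^i$, $C_i(\omega)$ and $\Psi^i(f,t)$ be the corresponding field, constant and limit in Proposition~\ref{prop:hybrid}. By the ergodic theorem,
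\[
  \limsup_{n \to \infty} n^{-2}|D_n\setminus\Gamma_n| \le |D\setminus D_i'| + c\,\varepsilon_i .
\]
So Lemmas~\ref{lem:admissible}--\ref{lem:compare} and~\ref{lem:cov} give, $\prob$-a.s.\ and for all $f$ and $t$,
\begin{equation}\label{eq:cauchy}
  \lim_{i \to \infty}\limsup_{n \to \infty}\,\bigl|\Psi_n(\varphi;f,t) - \Psi^i(f,t)\bigr| = 0 .
\end{equation}
The integrals in the definition of $\Psi^i(f,t)$ converge a.s.\ to $\int_D\me^{2f}\,\md Z$, and they are bounded by a multiple of $Z(D)$. Lemma~\ref{lem:apriori}-(i) for $h$ implies $\bE[\log_+Z(D)] < \infty$. The same lemma for $\varphi$, together with \eqref{eq:cauchy} and Fatou's lemma, shows that $(C_i(\omega))_i$ is bounded. If $C_*$ is any limit point, then dominated convergence yields
\begin{equation}\label{eq:Psi}
  \lim_{n \to \infty}\Psi_n(\varphi;f,t) = \bE\biggl[\Upsilon\Bigl(t - \frac12\log\Bigl(C_*\int_D\me^{2f}\,\md Z\Bigr)\Bigr)\biggr],
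\end{equation}
where the right-hand side is zero if $C_* = 0$.

\textsc{Step 2.} By Lemmas~\ref{lem:compare} and~\ref{lem:cov}, $\Psi_n(\varphi;0,t) \ge \Psi_n(\chi^1;0,t) - \frac12(c + |t|)$ for large $n$. Since $C_1(\omega) > 0$, we have $\liminf_{t \to -\infty}\Psi^1(0,t)/|t| \ge 1$. So the left-hand side of \eqref{eq:Psi} does not vanish identically, and $C_* > 0$.

The constant $C_* = C_*(\omega)$ is determined by \eqref{eq:Psi}. By the last statement of Lemma~\ref{lem:cov}, the argument gives the same limit for the field on $D_n + z$. Hence $C_*(\tau_z\omega) = C_*(\omega)$, and $C_*$ is deterministic by ergodicity.

\textsc{Step 3.} Replace $f$ by $sf$ in \eqref{eq:Psi}. The functions $s \mapsto \Psi_n(\varphi;sf,t)$ are convex and their limit is differentiable, so the derivatives at $s = 0$ converge. This gives
\[
  \lim_{n \to \infty}\bE^\omega\bigl[f(x_n/n)\,\ind_{\{M_n - m_n > t\}}\bigr] = \bE\biggl[\frac{\int_D f\,\md Z}{Z(D)}\Bigl(1 - \exp\bigl(-C_*Z(D)\,\me^{-2t}\bigr)\Bigr)\biggr]
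\]
for all $f$ and $t$, which is the convergence required in Definition~\ref{def:hom}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:iid}-(i)]
In both cases the standing hypotheses of Section~\ref{sec:kernel} are satisfied. Proposition~\ref{prop:expansion} and Corollary~\ref{cor:K2} give (K1) and (K2), so Theorem~\ref{thm:criterion} applies.
\end{proof}

\section{Leading order in the presence of traps}\label{sec:traps}
We use two consequences of Gaussian concentration, see \cite[Section~2.1]{AT07}. Let $\psi$ be a centred Gaussian field with variances at most $\Sigma^2$. Then $\Var[\max\psi] \le \Sigma^2$. Further, if the index set is covered by $\mathcal{I}_1,\dots,\mathcal{I}_k$, then
\begin{equation}\label{eq:union}
  \bE[\max\psi] \le \max_{i \le k}\,\bE\bigl[\max\nolimits_{\mathcal{I}_i}\psi\bigr] + \Sigma\sqrt{2\log k}.
\end{equation}

\subsection{Upper bound}
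\begin{proof}[Proof of Theorem~\ref{thm:leading}-(i)]
By Rayleigh's monotonicity principle,
\begin{equation}\label{eq:rayleigh}
  \Var[\varphi_x] \le \sigma^2\log n + c, \qquad \Var[\varphi_x - \varphi_y] \le 2\sigma^2\log|x-y| + c \quad (x \neq y).
\end{equation}
Let $r$ be a power of two, and call the square $rz + \{0,\dots,r-1\}^2$ \emph{bad} if $\mathcal{R}(\tau_{rz}\omega) > r$. For $x \in D_n$ let $r(x)$ be the smallest power of two $r$ such that either $r \ge n$ or the square of side $r$ containing $x$ is not bad. Put $\mathcal{I}_r = \{x \in D_n : r(x) = r\}$. If $r > 1$, this set is covered by bad squares of side $r/2$.

Fix $\delta > 0$. We combine the tail bound for $\mathcal{R}$ with Markov's inequality and the Borel--Cantelli lemma along powers of two. This shows that, $\prob$-a.s., for all large $n$ and all $r \le 2n$, the set $\mathcal{I}_r$ meets at most $n^{2+\delta}r^{-2-\beta}$ of the squares $Q$ of side $r$.

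Let $x,y \in \mathcal{I}_r$. By Corollary~\ref{cor:K2}-(i) and the proof of Lemma~\ref{lem:admissible}, or by \eqref{eq:rayleigh} if $r \ge n$, we have $\Var[\varphi_x - \varphi_y] \le 2\log n + 2\kappa\log r + c$. If $x$ and $y$ lie in the same square $Q$, this variance is at most $2\sigma^2\log r + c$. So the increments of $\varphi$ on $\mathcal{I}_r$ are dominated by those of
\[
  \psi_x = \sqrt{\log(2n/r)}\;\mathsf{N}_Q + G_x, \qquad G_x = \sqrt{\sigma^2\log r + c}\;\mathsf{N}_x, \qquad x \in \mathcal{I}_r \cap Q .
\]
Bounding a maximum by a sum, we get $\bE[\exp(2\vartheta\max_{Q}G)] \le c\,r^{2 + 2\vartheta^2\sigma^2}$ for $\vartheta \in (0,1]$. For $\vartheta = 1/\sigma$ this is $cr^4$. So for $\vartheta \le 1/\sigma$, Jensen's inequality gives the better bound $c\,r^{4\vartheta\sigma}$.

In the first two cases of \eqref{eq:theta} we have $2\theta^2\kappa \le \beta$. In the third case we have $\theta \le 1/\sigma$ and $4\theta\sigma = 2 + \beta + 2\theta^2$. In all cases, therefore, $\bE[\exp(2\theta\max_Q G)] \le c\,r^{2+\beta+2\theta^2}$, and
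\[
  \bE\bigl[\me^{2\theta\max\psi}\bigr] \le c\,n^{2+\delta}r^{-2-\beta}\,(n/r)^{2\theta^2}\,r^{2+\beta+2\theta^2} = c\,n^{2+2\theta^2+\delta}.
\]
By the inequalities of Sudakov--Fernique and Jensen,
\[
  \bE^\omega\bigl[\max\nolimits_{\mathcal{I}_r}\varphi\bigr] \le \Bigl(\theta + \frac1\theta + \frac{\delta}{2\theta}\Bigr)\log n + c .
\]
There are $O(\log n)$ values of $r$, so the claim follows from \eqref{eq:union} and \eqref{eq:rayleigh}.
\end{proof}

\subsection{Lower bounds}
Fix a closed square contained in $D$. Given $\rho \in (0,1)$, consider the squares of side $\lfloor n^\rho\rfloor$ of a regular tiling that lie in its $n$-fold dilate, and call them \emph{$\rho$-tiles}. The following lemma holds for a fixed environment.

\begin{lemma}\label{lem:lower}
Let $0 \le s < \rho < 1$ and $\delta > 0$, and let $\zeta,\sigma_1,\sigma_2 \ge 0$ satisfy
\begin{equation}\label{eq:constraints}
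  \sigma_2^2\,s \le \rho + \zeta, \qquad \sigma_1^2(1-\rho) + \sigma_2^2\,s \le 1 + \zeta .
\end{equation}
Suppose that, for $n$ along some sequence, a fraction bounded away from zero of the $\rho$-tiles contain a site $x$ with the following property. For all $z, z' \in \Lambda(x,n^s-1)$ and all $r \ge 4n^s$,
\begin{equation}\label{eq:trap}
\begin{aligned}
  g_{\Lambda(x,r)}(z,z) &\ge (1-\delta)\log r + \zeta\log n - c, \\
  \Var[\varphi_z - \varphi_{z'}] &\ge 2\sigma_2^2\log|z-z'| - c \qquad (z \ne z').
\end{aligned}
\end{equation}
Then, along this sequence, $\liminf\bE^\omega[M_n]/\log n \ge 2\sigma_1(1-\rho) + 2\sigma_2\,s - 3\sqrt\delta$.
\end{lemma}

\begin{proof}
Index the tiles by points of $\{0,\dots,N\}^2$, where $N$ is of order $n^{1-\rho}$. Keeping one parity class, we find a set $\mathcal{T}$ of at least $c'N^2$ indices of pairwise non-adjacent tiles, each with a site $x_i$ as in the statement.

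Let $h^\circ$ be the homogeneous DGFF on $\Z^2$ pinned at the origin, normalized so that $\Var[h^\circ_i - h^\circ_{i'}] = 2\log|i-i'| + O(1)$. With positive probability, $O(\log N)$ independent uniform translates of $\mathcal{T}$ by vectors in $\Lambda(0,N)$ cover $\{0,\dots,N\}^2$. The field $h^\circ$ has stationary increments, and its expected maximum on this square is at least $(2-o(1))\log N$ by \cite{BDG01}. So \eqref{eq: union} gives $\bE[\max_{\mathcal{T}}h^\circ] \ge (2-o(1))\log N$.

Let $h^i$, $i \in \mathcal{T}$, be independent homogeneous DGFFs on $\Lambda(x_i,n^s-1)$ with the same normalization, and put $\psi_z = \sigma_1h^\circ_i + \sigma_2h^i_z$ for $z \in \Lambda(x_i,n^s-1)$. Maximizing first $h^\circ$ and then $h^i$, we obtain
\[
  \bE[\max\psi] \ge \bigl(2\sigma_1(1-\rho) + 2\sigma_2\,s - o(1)\bigr)\log n .
\]

Now let $z$ and $z'$ belong to different indices $i$ and $i'$. The Gibbs--Markov property in two separated boxes around $x_i$ and $x_{i'}$, of radius $c'n^\rho|i-i'|$, gives
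\[
  \tfrac12\Var[\varphi_z - \varphi_{z'}] \ge \log|i-i'| + (\rho + \zeta - \delta)\log n - c .
\]
On the other hand, $\frac12\Var[\psi_z - \psi_{z'}] \le \sigma_1^2\log|i-i'| + \sigma_2^2\,s\log n + c$. Both bounds are affine in $\log|i-i'| \in [0,(1-\rho)\log n + c]$, and \eqref{eq:constraints} compares them at the two endpoints. Together with the second line of \eqref{eq:trap}, this shows that for large $n$ the increments of $\varphi + \sqrt{2\delta\log n}\;\mathsf{N}$ dominate those of $\psi$. The expected maximum of the added noise is at most $3\sqrt\delta\log n$, and the claim follows.
\end{proof}

To verify \eqref{eq:trap} we compare $\omega$ with a truncated environment $\omega' \ge \omega$. For the Boolean model, $\omega'$ is built from the radii $\mathsf{r}'_z = \mathsf{r}_z\ind_{\{\mathsf{r}_z \le K\}}$. For i.i.d.\ conductances, $\omega' = \omega \vee K^{-1}$. In both cases $\omega'$ is finitely dependent and bounded from below, so Proposition~\ref{prop:expansion} applies to it. By lattice symmetry, the homogenized matrices of $\omega$ and $\omega'$ are multiples of the identity. By \eqref{eq:Ahom}, the latter decreases to the former as $K \to \infty$.

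Given $\delta > 0$, we can thus fix $K$ so that the constant $\bar g'$ of $\omega'$ is at least $1-\delta$. Call a site $x$ \emph{typical} if the potential kernel of $\omega'$ satisfies
\[
  \sup_y\,\bigl|\pk'_x(y) - \bar g'\log(1+|y-x|)\bigr| \le K' .
\]
For large $K'$ this has probability as close to one as we wish. The test function in \eqref{eq:levels} for $\omega'$ has no larger energy with respect to $\omega$. So, for typical $x$ and $1 \le r_0 < r$, the effective resistance in $\omega$ between $\Lambda(x,r_0)$ and $\Lambda(x,r)^{\mathrm c}$ is at least $(1-\delta)\log(r/r_0) - c$. By the series law, for $z \in \Lambda(x,r_0-1)$,
\begin{equation}\label{eq:series}
  g_{\Lambda(x,r)}(z,z) \ge g_{\Lambda(x,r_0-1)}(z,z) + (1-\delta)\log(r/r_0) - c .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:leading}-(ii)]
\textsc{Step 1.} Let $E,E'$ be as in Definition~\ref{def:mixing}, with $r \ge 3$. After all discs of radius at least $r/3$ are deleted, the conductances in $E$ and in $E'$ are independent. Such a disc meets the given square of side $L$ with probability at most $cL^2r^{-2-\beta}$. So the model is mixing with exponent $\beta$. It is also ergodic, being a factor of an i.i.d.\ field. By part (i), \eqref{eq:rayleigh} and Gaussian concentration, only the lower bound on $\bE^\omega[M_n]$ remains to be proved.

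\textsc{Step 2.} If $\beta \ge \beta_c$, apply Lemma~\ref{lem:lower} to typical sites, with $s = \zeta = \sigma_2 = 0$, $\sigma_1 = 1$ and $\rho = \delta$, and let $\delta \downarrow 0$. If $\beta < \beta_c$, set $\sigma_1 = 1/\theta$ and
\[
  (\sigma_2,s) =
  \begin{cases}
    \bigl(1/\theta,\ (1-\theta^2)/\beta\bigr), & \beta \ge \beta_c/\sigma^2, \\[.5ex]
    \bigl(\sigma,\ (1-\theta^2)/(1+\beta/2-\theta^2)\bigr), & \beta < \beta_c/\sigma^2 .
  \end{cases}
\]
Let $\zeta = \kappa s$ and $\rho_0 = (1+\beta/2)s$. A direct computation from \eqref{eq:theta} shows that $\sigma_2 \le \sigma$, that $0 < s < \rho_0 < 1$, and that
\[
  \sigma_1^2(1-\rho_0) + \sigma_2^2\,s = 1 + \zeta, \qquad 2\sigma_1(1-\rho_0) + 2\sigma_2\,s = \theta + 1/\theta .
\]
In particular, \eqref{eq:constraints} holds for $\rho = \rho_0 + \delta$, and $\rho < 1$ if $\delta$ is small.

\textsc{Step 3.} Call $x$ a \emph{candidate} if it is typical and $\mathsf{r}'_x = 0$, and a \emph{trap} if in addition $\mathsf{r}_x \ge 8n^s$. For a trap $x$, all conductances in $\Lambda(x,4n^s)$ equal $\lambda$. The Gibbs--Markov property in two boxes of radius $|z-z'|_\infty/4$ then gives the second line of \eqref{eq:trap}. The first line follows from \eqref{eq:series} with $r_0 = 3n^s$, since $g_{\Lambda(x,r_0-1)}(z,z) \ge \sigma^2s\log n - c$.

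By the ergodic theorem, the candidates have positive density. Hence, for large $n$, a fraction bounded away from zero of the $\rho$-tiles contain at least $c'n^{2\rho}$ candidates each. Given the truncated radii, the candidates are traps independently, each with probability at least $c'n^{-2\rho_0}$. So any given one of these tiles fails to contain a trap with probability at most $\exp(-c'n^{2\delta})$. By the Borel--Cantelli lemma, the hypothesis of Lemma~\ref{lem:lower} holds $\prob$-a.s.\ for all large $n$. Letting $\delta \downarrow 0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iid}-(ii)]
Fix $\mu \in (\mu_*,1/8)$. There are $t_j \to \infty$ with $\prob[1/\omega(e) \ge t_j] \ge \me^{-\mu t_j}$. Choose $\zeta > 0$ so small that $\rho_0 = 8\mu\zeta$ satisfies $(1+\zeta)(1-\rho_0) > 1$. We consider the sequence $n = \lfloor\exp(t_j/(4\zeta))\rfloor$.

Call $x$ a \emph{candidate} if it is typical, has even coordinate sum, and $\omega' = K^{-1}$ on the four edges at $x$. Call it a \emph{trap} if in addition $\omega \le 1/t_j$ on these edges. For a trap we have $g_{\{x\}}(x,x) \ge t_j/4 \ge \zeta\log n$. So \eqref{eq:series} with $r_0 = 1$ gives \eqref{eq:trap} with $s = 0$. The candidates have positive density. Given $\omega'$, they are traps independently, each with probability at least $\me^{-4\mu t_j} \ge c'n^{-2\rho_0}$. As in the previous proof, Lemma~\ref{lem:lower} applies $\prob$-a.s., now with $\rho = \rho_0 + \delta$, $\sigma_2 = 0$ and $\sigma_1^2 = (1+\zeta)/(1-\rho)$. Letting $\delta \downarrow 0$, we get along our sequence
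\[
  \liminf\frac{\bE^\omega[M_n]}{m_n} \ge \sqrt{(1+\zeta)(1-\rho_0)} =: 1 + 3\varepsilon > 1 .
\]

Let $\Sigma_n^2$ be the largest variance of $\varphi$, and let $n$ be large. If $\Sigma_n \le \varepsilon m_n/2$, then $\bP^\omega[M_n \ge (1+\varepsilon)m_n] \ge 3/4$ by Chebyshev's inequality. Otherwise a single value of the field exceeds $(1+\varepsilon)m_n$ with probability bounded away from zero. This proves the claim in both cases.
\end{proof}

\end{document}
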